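\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\G}{\mathsf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\J}{\mathbb J}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\NS}{\mathrm N_S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vre}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
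\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Counting approximations in the optimal range]{Counting intrinsic Diophantine approximations in the optimal range:\\ simple groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational approximations to every point of a simply connected simple group over a global function field of large characteristic, with a power saving and in the optimal range of scales. We compute the critical exponent for $\SL_n$, $\Sp_{2n}$, $\Spin_n$ and $G_2$. In each case it is smaller than the exponent that a tempered automorphic spectrum would give.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Intrinsic Diophantine approximation}

Lang \cite{L65} asked how well a point of an algebraic group can be approximated by rational points of the same group. For simple groups over $\Q$, Ghosh, Gorodnik and Nevo bounded the height needed to reach a given accuracy in \cite{GGN13}, and counted the approximations in \cite{GGN21}. They proved that the number of $S$-integral points of height at most $h=\delta^{-\kappa}$ in a ball of radius $\delta$ is asymptotic to the expected volume, whatever the centre, provided that
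\begin{equation}\label{eq:ggn}
\kappa>\mathfrak q\,d/\fa .
\end{equation}
Here $d$ is the dimension of the group, $\fa$ is the growth exponent of its $S$-integral points, and $\mathfrak q\ge 2$ is the integrability exponent of the automorphic representation.

The pigeonhole principle requires only $\kappa\ge d/\fa$. This is expected to be the right exponent at almost every point, as is now known for the symmetric space of $\SL_n$ \cite{JK,AJ}. The spectral method, however, does not reach below $2d/\fa$ at every point, even when the spectrum is tempered.

\subsection{Effective density at every point}

The best studied case is that of golden gates in $\mathrm{SU}_2$, where $d/\fa=3/2$. Sarnak \cite{S15} observed that there are empty balls when $\kappa<2$, while the Ramanujan bound requires $\kappa>3$. The true threshold is conjectured to be $2$ (the ``covering exponent $4/3$''). Browning, Kumaraswamy and Steiner \cite{BKS} derived this from a twisted Linnik conjecture. For quadrics in at least five variables the optimal result is due to Sardari \cite{Sar19}. Over $\F_q[T]$, Sardari and Zargar proved the analogous theorem \cite{SZ1} and a conditional result in four variables \cite{SZ2}.

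In higher rank, Kamber and Varj\'u \cite{KV} showed that the worst-case exponent for lifting from $\SL_n(\Z/q\Z)$ to $\SL_n(\Z)$ is $2$. Their proof constructs a lift and does not count lifts. We know of no published asymptotic count below $2d/\fa$ that holds at every point of a higher-rank group, with denominators restricted to finitely many primes.

In this paper we find the threshold for the counting problem over function fields of large characteristic, for every Dynkin type and every matrix height. The only obstruction turns out to be an excess of rational points near the identity.

\subsection{Main results}\quad

{\bf Standing assumptions.} Fix a simply connected almost simple Chevalley group $\G_0$ of dimension $d$, with Lie algebra $\fg$. Fix also a faithful representation $\G_0\subset\GL_N$ over $\Z$ in which a split maximal torus is diagonal. The letter $C$ denotes constants depending only on these data. The prime $p$ is always large in terms of them; in particular, the trace form is non-degenerate on $\fg$. With $2\rho$ the sum of the positive roots, put
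$$
\fa:=\max\{\langle 2\rho,\mu\rangle:\ \langle\chi,\mu\rangle\le1\text{ for all weights $\chi$ of the representation}\},
$$
where $\mu$ runs over real coweights.

Let $F$ be a global function field of characteristic $p$ with constant field $k=\F_q$. Let $\infty$ be a place of degree one, $F_\infty=k((t))$, and let $A$ be the ring of functions regular away from $\infty$. Let $S$ be a non-empty set of places other than $\infty$, finite or infinite. We consider an $F$-subgroup $\G\subset\GL_N$ which is conjugate to $\G_0$ under $\GL_N(\cO_v)$ for each $v\in S\cup\{\infty\}$. For example, $\G=\G_0$ is allowed for every $S$.

\medskip

Write $G_\infty=\G(F_\infty)$, and let $G_S$ be the restricted product of the groups $\G(F_v)$, $v\in S$, over the subgroups $U_v=\G(F_v)\cap\GL_N(\cO_v)$. The group $\Gamma_S$ of $S$-integral points is a lattice in $G_\infty\times G_S$. We normalise Haar measures $m_S$ and $m_\infty$ so that $\prod U_v$ has volume one and $\Gamma_S$ has covolume one. For $\delta=q^{-m}$ with $m\ge1$, put
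$$
B(x,\delta):=\{y\in G_\infty:\ x^{-1}y\equiv1 \bmod t^m\}.
$$
A \emph{denominator} is an effective divisor $\fh=\sum e_v v$ supported on $S$. We put $|\fh|=q^{\deg\fh}$, $B_S(\fh)=\{b\in G_S:\|b\|_v\le q_v^{e_v}\text{ for all }v\}$, and
$$
\NS(x,\delta,\fh):=\big|\Gamma_S\cap\big(B(x,\delta)\times B_S(\fh)\big)\big|.
$$

By the \emph{model case} we mean $F=\F_q(T)$, $t=1/T$, $\G=\G_0$, $x=1$ and $\fh=(T^D)$. Then $\NS$ is the number of $\F_q$-points of the variety
$$
X(D,m):=\{g\in\G_0(\overline\F_p[t]):\ \deg g\le D,\ g\equiv1\bmod t^m\}.
$$
Define its \emph{excess} and the \emph{critical exponent} by
\begin{align*}
E(D,m)&:=\dim X(D,m)-(\fa D-dm),\\
\kappa_0&:=\inf\Big\{\kappa>0:\ \limsup_{D\to\infty}E(D,\lfloor D/\kappa\rfloor)/D\le0\Big\}.
\end{align*}
The number $\kappa_0$ depends only on $\G_0\subset\GL_N$ and possibly on $p$. We will see that it is bounded independently of $p$.

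\begin{thm}\label{th:main}
{\rm(i)} For every $\vre>0$ there are $p_0$ and $\eta>0$, depending only on $\vre$ and $\G_0\subset\GL_N$, with the following property. If $p\ge p_0$, then for every $x\in G_\infty$,
$$
\Big|\NS(x,\delta,\fh)-m_\infty\big(B(x,\delta)\big)\,m_S\big(B_S(\fh)\big)\Big|\le\delta^d|\fh|^{\fa-\eta}
$$
whenever $|\fh|\ge\delta^{-\kappa_0-\vre}$ and $\deg\fh\ge D_0$. The bound $D_0$ is uniform over $x$ in bounded sets. In the model case it is the same for all powers $q$ of $p$.

{\rm(ii)} The exponent $\kappa_0$ cannot be lowered. If $\kappa<\kappa_0$, there are $\gamma>0$ and arbitrarily large $D$ such that in the model case, for $m=\lfloor D/\kappa\rfloor$ and a suitable power $q$ of $p$, the count exceeds the volume by a factor of at least $|\fh|^\gamma$.
\end{thm}

Summing over denominators gives the count considered in \cite{GGN21}. Let $B_S(h)$ be the set of $b\in G_S$ with $\prod_v\|b\|_v\le h$, and define $\NS(x,\delta,h)$ accordingly.

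\begin{cor}\label{cor:main}
Suppose that $S$ is finite, or that the maximum defining $\fa$ is attained at a cocharacter. For every $\vre>0$ there are $p_0$ and $\eta>0$ as above such that, for $p\ge p_0$ and $h\ge\delta^{-\kappa_0-\vre}$,
$$
\NS(x,\delta,h)=m_\infty\big(B(x,\delta)\big)\,m_S\big(B_S(h)\big)\big(1+O(h^{-\eta})\big),
$$
uniformly over $x$ in bounded subsets of $G_\infty$.
\end{cor}

\subsection{Examples}

We compute the critical exponent in every classical type and in type $G_2$.

\begin{thm}\label{th:examples}
The critical exponent has the following values.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|l|c|c|c}
\G_0&\text{\rm representation}&\fa&\kappa_0&2d/\fa\\ \hline
\SL_n,\ n\ge2&\text{\rm standard}&n^2-n&2&2+\frac2n\\
\Sp_{2n},\ n\ge2&\text{\rm standard}&n^2+n&3-\frac2{n+2}&4-\frac2{n+1}\\
\Spin_n,\ n\ge6&\text{\rm spin, }N=2^{\lfloor n/2\rfloor}&2n-4&\frac n2&\frac{n(n-1)}{2(n-2)}\\
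G_2&N=7&6&\frac{11}3&\frac{14}3
\end{array}
$$
In all these cases Corollary \ref{cor:main} applies to every $S$.
\end{thm}

The last column is the range that \eqref{eq:ggn} would give with $\mathfrak q=2$. For $\SL_n$ with $n\ge3$ one has $\mathfrak q=2(n-1)$, so \eqref{eq:ggn} actually requires $\kappa>2n-2/n$. Replacing a representation by a multiple does not change $X(D,m)$. Hence the exponent $2$ also applies to norm one groups of central division algebras split at $\infty$ and on $S$.

\begin{rem}
(1) For $\SL_n$ the exponent $2$ is optimal for each fixed $q$ and every $S$, even for the existence of one approximation. Let $m\ge2$, $u=1+t^{m-1}$ and $x=\mathrm{diag}(u,u^{-1},1,\dots,1)$. Every $r\in B(x,\delta)$ has $|\tr r-n|_\infty=(q\delta)^2$. By the product formula, a rational such $r$ has height at least $(q\delta)^{-2}$.

(2) We prove nothing here over number fields, where the problem remains open. The characteristic must grow as $\vre\to0$. For groups and representations outside the table we do not evaluate $\kappa_0$.
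\end{rem}

\subsection{Method of proof}

We use the spectral method only at the fixed scale $\delta=q^{-1}$. The solutions in a smaller ball are the $k$-points of a variety of large dimension, and we show that its cohomology in high degrees does not depend on the ball. These varieties are singular in bounded codimension and need not be complete intersections, so the usual estimates do not apply. However, the rescaling $t\mapsto\tau t$ degenerates all of them to one cone of polynomial loops. Near each \emph{free} loop, left and right multiplication trivialise the family, singularities included. The remaining loops have codimension proportional to $\deg\fh$ as soon as $\kappa>\kappa_0$.

The comparison of point counts through vanishing cycles goes back to Katz's appendix to \cite{H91}. Its combination with exponential bounds on Betti numbers, to obtain results for fixed $q$, follows Sawin \cite{Saw}. Freeness is adapted from the theory of rational curves. In characteristic zero, Lehmann, Riedl and Tanimoto \cite{LRT} obtained linear bounds on the codimension of non-free curves.

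The computation of $\kappa_0$ uses the known symplectic form on slices in the affine Grassmannian \cite{KWWY}. We prove an isotropy statement for arbitrary conjugacy classes. It is modelled on the Lagrangian property of Hitchin fibres \cite{Gi} and their multiplicative versions \cite{EP}; compare also the dimension formula in \cite{Chi}.

Section \ref{sec:cones} contains an abstract counting theorem. Theorem \ref{th:main} and Corollary \ref{cor:main} are deduced from it in Section \ref{sec:main}, and Theorem \ref{th:examples} is proved in Section \ref{sec:exponent}.

\section{Point counting in conical families}\label{sec:cones}

A \emph{cone} is a non-empty closed subscheme of an affine space which is stable under a linear action of $\Gm$ with positive weights. Every irreducible component of a cone contains the origin. This has two consequences that we use repeatedly. Imposing $r$ equations that hold at the origin lowers the dimension by at most $r$. Also, by semicontinuity, the fibre over the origin has the largest dimension among the fibres of an equivariant map of cones.

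Let $\cY$ be a cone over $k=\F_q$ and $\J$ an affine space with positive weights. Let $\pi:\cY\to\J$ be equivariant, and let $\tau$ be a function of weight one on $\cY$. Put
$$
\cY_0=\{\pi=0\},\qquad X=\{\pi=0,\ \tau=0\},\qquad Y_b=\{\pi=b,\ \tau=1\}.
$$
We call $y\in X(\bar k)$ a \emph{product point} if the formal completions of $\cY_{\bar k}$ at $y$ and of $(\J\times\cY_0)_{\bar k}$ at $(0,y)$ are isomorphic, compatibly with their maps to $\J$ and with $\tau$.

\begin{thm}[counting in conical families]\label{th:cone}
Suppose that all points of $X(\bar k)$ outside a subcone $Z$ are product points. Suppose that each $Y_b$ is defined by at most $M$ equations of degree at most $e$ in at most $M$ variables. Then for every $b\in\J(k)$,
$$
\big||Y_b(k)|-|Y_0(k)|\big|\le 2(4e+9)^{2M}\,q^{1+(\dim X+\dim Z)/2}.
$$
\end{thm}

\begin{proof}
Put $n=\dim X$ and $z=\dim Z$, and write $\PP(\cdot)$ for weighted projectivisation. Consider the projective family
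$$
f':\ \cX'=\{([y],u)\in\PP(\cY)\times\A^1:\ \pi(y)=(u\tau(y))\cdot b\}\longrightarrow\A^1 .
$$
Its fibre over $u$ is $Y_{u\cdot b}\sqcup\PP(X)$ and has dimension at most $n$. We claim that, for a prime $\ell\ne p$,
\begin{equation}\label{eq:const}
R^if'_*\Q_\ell\ \text{ is geometrically constant for }i>n+z+2 .
\end{equation}

Assume this for the moment. The trace formula and Deligne's bound on weights \cite[3.3.4]{D80} give
$$
|Y_b(\F_{q^\nu})|-|Y_0(\F_{q^\nu})|=O\big(q^{\nu(n+z+2)/2}\big)\qquad(\nu\to\infty).
$$
By Bombieri \cite{B78}, the zeta function of each $Y_b$ has total degree at most $(4e+9)^{2M}$. So the left side is a sum of at most $2(4e+9)^{2M}$ terms $\pm\alpha^\nu$. Those with $|\alpha|>q^{(n+z+2)/2}$ must cancel, and the theorem follows on taking $\nu=1$.

To prove \eqref{eq:const} we work over $\bar k$. Let
$$
\widetilde\cX=\{(y,w,u,s)\in\cY\times\A^3:\ \pi(y)=(usw)\cdot b,\ \tau(y)=sw\}.
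$$
Give $w$ weight one, and let $\cX$ be the projectivisation of $\widetilde\cX$ in $(y,w)$. It is proper over the $(u,s)$-plane. Over $s\ne0$ it equals $\cX'\times\Gm$, and over $s=0$ it equals $\PP(X\times\A^1)\times\A^1_u$. Let $\Psi$ be the complex of nearby cycles of $\Q_\ell$ at $s=0$, and let $f$ be the projection of the special fibre to $\A^1_u$. Nearby cycles commute with proper direct image, so
\begin{equation}\label{eq:push}
Rf_*\Psi=Rf'_*\Q_\ell .
\end{equation}
Put $\overline Z=\PP(Z\times\A^1)$, which has dimension $z$, and let $U$ be its complement in $\PP(X\times\A^1)$.

\smallskip
\emph{The part over $U$.} Call a complex $\mathcal K$ on $W\times\A^1_u$ \emph{horizontal} if it is pulled back from $W$. As $\A^1$ is acyclic, this means that $\mathrm{pr}^*R\mathrm{pr}_*\mathcal K\to\mathcal K$ is an isomorphism. Hence the property is \'etale local on $W$ and passes to direct summands. It is also preserved by pull-back and by finite direct image in the variable $W$.

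By Artin approximation \cite[Cor.~2.6]{A69}, a product point has a common \'etale neighbourhood in $\cY$ and in $\J\times\cY_0$, over $\J\times\A^1$. Now $\widetilde\cX$ is the base change of $\cY$ along $(w,u,s)\mapsto((usw)\cdot b,sw)$. The same base change of $\J\times\cY_0$ is
$$
\{(y,w,s)\in\cY_0\times\A^2:\ \tau(y)=sw\}\times\A^1_u,
$$
whose nearby cycles are horizontal. At $s=0$ the base change is along a constant map, so both \'etale maps become products with the identity of $\A^1_u$. Therefore the nearby cycles of $\widetilde\cX$ are horizontal over $(X\smallsetminus Z)\times\A^1_w$.

To pass to $\cX$, take a coordinate $y_i$, of weight $\nu$, and put $\cT=\{y_i=1\}\subset\widetilde\cX$. The action map $\cT\times\Gm\to\{y_i\ne0\}$ is a base change of $\lambda\mapsto\lambda^\nu$. It is thus composed of an \'etale map and a universal homeomorphism, and the nearby cycles of $\cT$ are horizontal away from $Z$. The chart $\{y_i\ne0\}$ of $\cX$ is the finite quotient $\cT/\mu_\nu$, on which $\Q_\ell$ is a direct summand of the direct image of $\Q_\ell$. It follows that $\Psi$ is horizontal over $U$. In particular, the sheaves $R^if_!(\Psi|_{U\times\A^1})$ are constant.

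\smallskip
\emph{The part over $\overline Z$.} Since $\dim\cX'\le n+1$, the support of $\mathcal H^j\Psi$ has dimension at most $n+1-j$ \cite[4.4.2]{BBD}. So $H^a(\overline Z\times\{u\},\mathcal H^j\Psi)$ vanishes unless
$$
a\le2\min(z,n+1-j)\le z+n+1-j .
$$
Hence $H^i(\overline Z\times\{u\},\Psi)=0$ for $i>n+z+1$. Excision and \eqref{eq:push} now give \eqref{eq:const}.
\end{proof}

\section{Proof of the main results}\label{sec:main}

Throughout, $D=\deg\fh$ and $\delta=q^{-m}$. We write $g\cdot a=gag^{-1}$ for the adjoint action.

\subsection{The spectral estimate}

The first lemma is the argument of \cite{GGN21}, transposed to our setting.

\begin{lem}\label{l:spec}
We have $m_\infty(B(x,\delta))\le q^{-d(m-1)}$ and $m_S(B_S(\fh))\le C^Dq^{\fa D}$. Moreover,
$$
\big|\NS(x,\delta,\fh)-m_\infty(B(x,\delta))\,m_S(B_S(\fh))\big|\le n(x)\,C^Dq^{(1-1/d)\fa D},
$$
where $n(x)$ is bounded on bounded sets and $n(1)=1$.
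\end{lem}

\begin{proof}
Let $U=B(1,\delta)\times\prod U_v$ and $u=m_\infty(B(1,\delta))$. Since $\Gamma_S\cap U=\{1\}$ already for $m=1$, we have $u\le q^{-d(m-1)}$. The $v$-component of $B_S(\fh)$ is a union of at most $C^{e_v}$ double cosets of $U_v$. They are indexed by dominant $\mu$ with $\langle2\rho,\mu\rangle\le\fa e_v$, and their volumes lie between $q_v^{\langle2\rho,\mu\rangle}$ and $Cq_v^{\langle2\rho,\mu\rangle}$. This gives the second bound.

By strong approximation \cite{P77}, the representation $R$ on $L^2_0(\Gamma_S\backslash G_\infty\times G_S)$ has no non-zero $\G(F_v)$-fixed vector. Its matrix coefficients between $U_v$-fixed unit vectors are therefore bounded on the double coset of $\mu$ by $(1+j)q_v^{-j/2}$, where $j$ is the value of the highest root on $\mu$. In rank at least two this is \cite[Thm.~1.1]{Oh}. In rank one it is temperedness, which follows from \cite{Dr} and the Jacquet--Langlands correspondence. Since $j/2\ge\langle2\rho,\mu\rangle/d$, multiplying over $v$ shows that $\int_{B_S(\fh)}R(b^{-1})\,db$ has norm at most $C^Dq^{(1-1/d)\fa D}$ on $L^2_0$.

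Finally let $\varphi_x(g)=u^{-1}\sum_{\gamma\in\Gamma_S}1_{xU}(\gamma g)$. It has integral one and squared norm $|\Gamma_S\cap xUx^{-1}|/u$. Unfolding gives
$$
\NS(x,\delta,\fh)=u\int_{B_S(\fh)}\langle R(b^{-1})\varphi_x,\varphi_1\rangle\,db ,
$$
and the estimate follows on separating the constant functions.
\end{proof}

Apply the lemma in the model case and let $q\to\infty$. The Lang--Weil estimate gives $\kappa_0\le d^2/\fa$, and trivially $\kappa_0\ge d/\fa$.

The variety $X(D,m)$ is a cone with origin $g=1$ for the action $g(t)\mapsto g(\lambda t)$, and $X(D,m+1)$ is cut out of it by $d$ equations. Hence
\begin{equation}\label{eq:mono}
E(D,m)\le E(D,m+1).
\end{equation}
In particular every $\kappa>\kappa_0$ belongs to the set defining $\kappa_0$.

\subsection{Free loops}

Let $K\supset\bar k$ be a field and $g\in\G_0(K[t])$. Write its Cartan decomposition as $g=k_1t^\mu k_2$, with $k_i\in\G_0(K[[t^{-1}]])$ and $\mu$ dominant. A derivation $\partial$ of $K/\bar k$ acts on coefficients, and differentiating the decomposition gives
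\begin{equation}\label{eq:tangent}
\partial g\,g^{-1}\in L+g\cdot L,\qquad L:=\fg(K[[t^{-1}]]).
\end{equation}

Fix an integer $c\ge1$ and put $\Lambda_c=t^{-c}\fg[t^{-1}]$. We call $g\in X(D,m)$ \emph{free} if
\begin{equation}\label{eq:free}
\fg[t,t^{-1}]=t^m\fg[t]+\Lambda_c+g\cdot\Lambda_c .
\end{equation}

\begin{prop}\label{p:free}
The non-free loops form a subcone $Z(D,m)$ of $X(D,m)$. For every $m'\ge m$,
$$
\dim Z(D,m)\le\dim X(D,m')+(d-1)(m'-m)+c+\frac{C(D+m+c)}{\log p}.
$$
\end{prop}

\begin{proof}
Pair $\phi,v\in\fg[t,t^{-1}]$ by the coefficient of $t^{m-1}$ in $\tr(\phi v)$. By duality, $g$ is non-free exactly when there is a non-zero $\phi\in\fg[t]$ with
\begin{equation}\label{eq:phi}
\deg\phi\le m+c-2,\qquad\deg(g^{-1}\cdot\phi)\le m+c-2 .
\end{equation}
These conditions are linear in $\phi$ and invariant under rescaling of $t$, so $Z(D,m)$ is a cone. Let $V$ be an irreducible component of the variety of pairs $(g,\phi)$ satisfying \eqref{eq:phi}, on which $\phi$ is not identically zero. The equations have degree at most $C$, so $\deg V\le C^{D+m+c}$ by B\'ezout's theorem.

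Let $b$ be the dimension of the image of $V$ under $(g,\phi)\mapsto g\bmod t^{m'}$. On $X(D,m)$, the fibres of reduction modulo $t^{m'}$ have dimension at most $\dim X(D,m')$. It therefore suffices to bound $b$ by the last three terms in the statement.

We first bound the generic rank $r$ of the differential of this map. Let $K=\bar k(V)$, and let $(g,\phi)$ be the generic point. For a derivation $\partial$ of $K$ put $v=\partial g\,g^{-1}\in t^m\fg(K[t])$. By \eqref{eq:tangent} and \eqref{eq:phi}, the polynomial $\tr(\phi v)$ has degree at most $m+c-2$. It is divisible by $t^m$, so it vanishes for all $\partial$ in a subspace of codimension at most $c$. The solutions of $\tr(\phi v)=0$ in $t^m\fg(K[t])$ form a $K[t]$-module of rank $d-1$. Hence $r\le(d-1)(m'-m)+c$.

The map may be inseparable, but only to a small extent. Choose a transcendence basis of $K$ among the coordinates, including $b$ coefficients of $g\bmod t^{m'}$, and let $K_0$ be the field it generates over $\bar k$. Then $\dim_K\Omega_{K/K_0}\ge b-r$, and so
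$$
p^{\,b-r}\le[K:K_0K^p]\le[K:K_0]\le\deg V .
$$
Thus $b\le r+C(D+m+c)/\log p$.
\end{proof}

\subsection{Degeneration to polynomial loops}

Let $x$ lie in a fixed bounded set. From now on $c$ is large in terms of this set, $F$ and $\G$. In the model case $c\le C$ will do.

Choose $P\in\GL_N(k[[t]])$ with $P^{-1}\G P=\G_0$. Let $I\subset F$ consist of the functions whose poles away from $\infty$ are bounded by $\fh$. Inside $\Mat_N(k((t)))$ put
\begin{gather*}
\cM=P^{-1}x^{-1}\Mat_N(I)P,\\
\cA_1=P^{-1}x^{-1}\Mat_N(A)\,xP,\qquad\cA_2=P^{-1}\Mat_N(A)P .
\end{gather*}
Then $\cA_1\cM\cA_2\subset\cM$. Non-zero elements of $\cM$ have order at most $D':=D+c$ in $t$.

Let $R$ be a $k$-algebra with a chosen element $\tau$. For a series $f=\sum_{i\ge j}f_it^i$ put $f^{(j)}=\sum_i f_i\tau^{i-j}t^i$. Let $\cM_R$ be the $R$-span of all $f^{(j)}$ with $f\in\cM$ of order at least $j$, and define $\cA_{1,R}$ and $\cA_{2,R}$ in the same way. Since $(ff')^{(j+j')}=f^{(j)}f'^{(j')}$, the last two are rings and $\cM_R$ is a bimodule over them. Define
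$$
\cY(R)=\{(g,\tau):\ g\in\cM_R\cap\G_0(R[[t]]),\ g(0)=1\}.
$$

Choose a basis of $\cM$ whose leading terms are linearly independent. The series $f^{(j)}$, with $f$ a basis element of order $j\ge0$, form a finite basis of $\cM_R\cap\Mat_N(R[[t]])$. The condition $g(0)=1$ fixes the coordinates with $j=0$. Under $(g(t),\tau)\mapsto(g(\lambda t),\lambda\tau)$ the other coordinates have weights $j>0$. So $\cY$ is a cone. (If it is empty, the estimate \eqref{eq:relative} below is trivial.)

Let $\mathrm{pr}:\Mat_N\to\fg$ be the orthogonal projection for the trace form, and put
$$
\J=t\fg[t]/t^m\fg[t],\qquad\pi(g)=\mathrm{pr}(g-1)\bmod t^m .
$$
The map $g\mapsto\mathrm{pr}(g-1)$ is \'etale at $1\in\G_0$. So $\pi$ identifies the kernel of $\G_0(R[t]/t^m)\to\G_0(R)$ with $\J(R)$. In the notation of Section \ref{sec:cones}, the substitution $r=xPgP^{-1}$ gives
\begin{equation}\label{eq:counts}
|Y_0(k)|=\NS(x,\delta,\fh),\qquad\sum_{b\in\J(k)}|Y_b(k)|=\NS(x,q^{-1},\fh),
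\end{equation}
while $X\subset X(D',m)$.

The group $\G$ is defined by at most $C$ polynomials over $A$ of degree at most $C$. Evaluated at $r$, each takes values in a Riemann--Roch space of dimension at most $CD'$. So $Y_b$ is defined by at most $C(D'+m)$ equations of degree at most $C$, in at most $CD'$ variables.

\begin{lem}\label{l:moves}
Let $\cA$ be $\cA_1$ or $\cA_2$, let $\xi\in\fg(k)$, and let $j\ge c$. There is a series $1+\sum_{i\ge1}u^if_i\in\G_0(k((t))[[u]])$ such that $f_i\in\cA$ has order at least $-ij$, and $f_1=t^{-j}\xi+O(t^{1-j})$.
\end{lem}

\begin{proof}
Write $\Mat_N(F)=\fg_F\oplus\fg_F^\perp$, with $\fg_F=\mathrm{Lie}\,\G$, and choose bases of both summands in $\Mat_N(A)$. In the formal neighbourhood of $1$, the group $\G$ consists of the elements $1+y+w$ with $w=Q(y,w)$. Here $Q$ is a polynomial map over $F$ with no terms of degree less than two. Let $a\in A\smallsetminus\{0\}$ clear its denominators. For $y\in aA^d\subset\fg_F$, solving $w=Q(uy,w)$ by iteration gives a series $1+uy+w(u)$ in $\G$ with coefficients in $\Mat_N(A)$.

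Conjugating it by $(xP)^{-1}$ gives a series with coefficients $f_i\in\cA_1$. This is the unique series $\psi$ in $\G_0$ with $\psi(0)=1$ and $\mathrm{pr}(\psi-1)=uf_1$. So $f_i$ is a homogeneous polynomial of degree $i$ in $f_1$ with coefficients in $k$. As $aA^d$ is cocompact in $F_\infty^d$, we can choose $y$ so that $f_1=t^{-j}\xi+O(t^{1-c})$. For $\cA_2$, replace $x$ by $1$.
\end{proof}

\begin{lem}\label{l:product}
Every free loop $g_0\in X(\bar k)$ is a product point.
\end{lem}

\begin{proof}
By \eqref{eq:free}, the space $\fg[t,t^{-1}]/t^m\fg[t]$ has a basis $(w_\alpha)$ in which each element has one of the forms $t^{-j}\xi$ and $g_0\cdot t^{-j}\xi$, with $j\ge c$ and $\xi\in\fg(k)$. Order this basis. Apply Lemma \ref{l:moves} with $\cA_1$ for elements of the first form and with $\cA_2$ for the second, and put
$$
\psi_\alpha(u)=1+\sum_{i\ge1} u^if_i^{(-ij)} .
$$
This series arises by the substitution $(t,u)\mapsto(\tau t,\tau^ju)$, so it still satisfies the equations of $\G_0$.

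Let $R$ be a finite-dimensional local $\bar k$-algebra with maximal ideal $\mathfrak m$, and let $\tau\in\mathfrak m$. All $f^{(j)}$ are then Laurent polynomials. For a finitely supported family $u=(u_\alpha)$ in $\mathfrak m$, let $k_1(u)$ and $k_2(u)$ be the ordered products of the $\psi_\alpha(u_\alpha)$ of the first and second form. They are units of $\cA_{1,R}$ and $\cA_{2,R}$. Hence $\Phi_u(g)=k_1(u)\,g\,k_2(u)$ is a bijection of $\cM_R\cap\G_0(R[t,t^{-1}])$.

Let $(g,\tau)\in\cY(R)$ lift $(g_0,0)$ and let $b\in\J(R)$ lift $0$. We claim that, for either sign, there is exactly one $u$ such that $g'=\Phi_u^{\pm1}(g)$ lies in $\G_0(R[t])$ and reduces modulo $t^m$ to the element corresponding to $b$.

We use induction on $\dim R$. Let $\mathfrak n\ne0$ be an ideal in $\mathfrak m$ with $\mathfrak{mn}=0$, and let $u$ lift the solution modulo $\mathfrak n$. Since $\G_0$ is smooth, there is $g''\in\G_0(R[t])$ which agrees with $g'$ modulo $\mathfrak n$ and has the required reduction modulo $t^m$. Then $g'=(1+w)g''$ with $w\in\fg[t,t^{-1}]\otimes\mathfrak n$, and $u$ is a solution exactly when $w\in t^m\fg[t]\otimes\mathfrak n$. Adding $\iota_\alpha\in\mathfrak n$ to $u_\alpha$ changes $w$ by $\pm\sum\iota_\alpha w_\alpha$. There is thus a unique correction, which proves the claim.

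With the plus sign, the claim defines a map $(b,g)\mapsto\Phi_u(g)$ from the completion of $\J\times\cY_0$ to that of $\cY$. With the minus sign and $b=0$, it defines a map $g'\mapsto(\pi(g'),\Phi_u^{-1}(g'))$ in the other direction. By uniqueness these maps are functorial in $R$ and inverse to each other. They respect $\tau$ and the maps to $\J$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $m'=\lfloor D'/(\kappa_0+\vre/2)\rfloor$. We have $m\le D/(\kappa_0+\vre)$ and $d/\fa\le\kappa_0\le d^2/\fa$. Hence $m\le CD$, and $m'-m\ge\gamma_1D-1$ with $\gamma_1>0$ depending only on $\vre$ and $\G_0\subset\GL_N$. By the definition of $\kappa_0$,
$$
\dim X(D',m')\le\fa D-dm'+o(D).
$$
Let $Z=X\cap Z(D',m)$. By \eqref{eq:mono} and Proposition \ref{p:free},
\begin{align*}
\dim X&\le\fa D-dm+o(D),\\
\dim Z&\le\fa D-dm-\gamma_1D+CD/\log p+o(D).
\end{align*}
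Lemma \ref{l:product} allows us to apply Theorem \ref{th:cone}. Averaging over $b$ and using \eqref{eq:counts}, we obtain
\begin{equation}\label{eq:relative}
\big|\NS(x,\delta,\fh)-q^{-d(m-1)}\NS(x,q^{-1},\fh)\big|\le\delta^d|\fh|^{\fa-\gamma_1/2+C/\log p+o(1)} .
\end{equation}
Now evaluate $\NS(x,q^{-1},\fh)$ by Lemma \ref{l:spec}. For large $p$ this gives (i), with $\eta=\frac13\min(\gamma_1,\fa/d)$. Apart from the fixed data, $D_0$ depends only on $p$, $\vre$, $c$ and $n(x)$. This gives the stated uniformity.

For (ii), there are $\gamma>0$ and arbitrarily large $D$ with $E(D,\lfloor D/\kappa\rfloor)\ge2\gamma D$. Choose $q$ large, and such that a component of top dimension is defined over $\F_q$. By Lang--Weil the count is at least $\frac12q^{\fa D-dm+2\gamma D}$. By Lemma \ref{l:spec} the volume is at most $C^Dq^{\fa D-dm+d}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
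We may assume that $h$ is large. Put $D=\log_qh$, and let $\mathcal H$ be the set of denominators with $|\fh|\le h$. By M\"obius inversion, the indicator of $B_S(h)$ is a signed sum of at most $2^D|\mathcal H|$ indicators of sets $B_S(\fh)$ with $\fh\in\mathcal H$.

Put $h_1=h^{(\kappa_0+\vre/2)/(\kappa_0+\vre)}$, and use Theorem \ref{th:main} with $\vre/2$. A term with $|\fh|\ge h_1$ has error at most $\delta^dh^{\fa-\eta}$. For the other terms, both the count and the volume are at most those of a larger denominator of norm $\asymp h_1$, and so are $\ll\delta^dC^Dh_1^\fa$. Since $C^D=h^{\log C/\log q}$, the total error for large $p$ is $\ll\delta^d|\mathcal H|h^{\fa-\eta'}$, with $\eta'>0$ independent of $p$.

It remains to check that $m_S(B_S(h))\gg|\mathcal H|h^\fa D^{-O(1)}$. If $S$ is finite, then $|\mathcal H|\le(1+D)^{|S|}$, and a single double coset at one place has volume $\gg h^\fa$. If $\fa$ is attained at a cocharacter, the elements of exact denominator $\fh$ have volume at least $|\fh|^\fa$. Adding to each $\fh$ the largest possible multiple of a fixed place shows that at least $|\mathcal H|/(1+D)$ members of $\mathcal H$ have $|\fh|\gg h$.
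\end{proof}

\section{Computation of the critical exponent}\label{sec:exponent}

\subsection{Loops with a given characteristic polynomial}

Let $m\ge2$, and let $V\subset X(D,m)$ be an irreducible closed subvariety, stable under conjugation by $\G_0$. Let $K=\bar k(V)$, and let $g\in\G_0(K[t])$ be the generic point. We denote by $\mu$ its Cartan type, so that $\langle2\rho,\mu\rangle\le\fa D$, and by $s$ the dimension of its conjugacy class. By \cite{R67}, $s$ is the rank of $a\mapsto a-g\cdot a$ on $\fg$. Let $\beta$ be the dimension of the family of characteristic polynomials of elements of $V$.

\begin{prop}\label{p:iso}
We have $\dim V\le\beta+\langle\rho,\mu\rangle-s(\lfloor m/2\rfloor-1)$.
\end{prop}

\begin{proof}
Replace $V$ by a component, through a general point, of a fibre of the characteristic polynomial map. We may then assume that $\beta=0$. The eigenvalues of $g$ are functions on a finite cover $\Sigma$ of the $t$-line over $\bar k$. Over $K(\Sigma)$ we can write $g=y\gamma y^{-1}$, with $y\in\GL_N(K(\Sigma))$ and $\gamma\in\GL_N(\bar k(\Sigma))$. Derivations of $K/\bar k$ act on $K(\Sigma)$, kill $\gamma$, and preserve the local rings of $\Sigma_K$.

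Fix a pair of derivations $\partial=(\partial_1,\partial_2)$. For pairs of matrices write $a\wedge b=\tr(a_1b_2-a_2b_1)$. Put
$$
a=\partial y\,y^{-1},\qquad v=\partial g\,g^{-1}=a-g\cdot a,\qquad\omega=a\wedge v .
$$
Changing $a$ by matrices that commute with $g$ does not change $\omega$. The equation $v=a-g\cdot a$ is solvable over $K(t)$, so $\omega\in K(t)$.

\smallskip
\emph{Step 1: $\omega\in t^mK[t]$.} Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues, and let $Q\subset\GL_N$ be the stabiliser of the flag of kernels of $\prod_{i\le j}(\gamma-\lambda_i)$. Since $\gamma$ acts by scalars on the graded pieces, it acts trivially on $\mathrm{Lie}\,Q/(\mathrm{Lie}\,Q)^\perp$.

Take a place where $t$ is finite. The Iwasawa decomposition of $y$ gives $a=a'+a''$, with $a'$ integral and $a''$ in $y\cdot\mathrm{Lie}\,Q$. Write $v=v'+v''$ accordingly. Then $a''\wedge v''=0$, so
$$
\omega=a'\wedge v+a''\wedge v'=a'\wedge v-(g^{-1}\cdot v'')\wedge a' .
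$$
Both $v$ and $v'$ are divisible by $t^m$ at this place. Hence so are $v''$ and $\omega$.

\smallskip
\emph{Step 2: if $v=l+l'$ as in \eqref{eq:tangent}, with $l$ in $L$ and $l'$ in $g\cdot L$, then $l\wedge v\equiv\omega$ modulo $K[[t^{-1}]]$.} Let $\cO$ be the completed local ring at a pole of $t$. It has a uniformiser killed by $\partial$. Say that a pair $b$ \emph{preserves} an $\cO$-lattice $\Lambda$ if the operators $\partial_i-b_i$ do. Two such pairs differ by endomorphisms of $\Lambda$. Lattices which are diagonal in a common basis $y'$ are all preserved by $\partial y'\,y'^{-1}$.

A \emph{marked lattice} is a lattice together with a pair preserving it. For lattices $\Lambda,\Lambda'$ with markings $\alpha,\alpha'$, choose $b$ preserving both, and put
$$
[\Lambda,\Lambda']=(\alpha-\alpha')\wedge b \pmod{\cO}.
$$
Writing $\alpha-\alpha'=(\alpha-b)+(b-\alpha')$ shows that this does not depend on $b$. We claim that
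\begin{equation}\label{eq:cocycle}
[\Lambda,\Lambda']+[\Lambda',\Lambda'']=[\Lambda,\Lambda''].
\end{equation}
This is clear if the three lattices are diagonal in one basis. Such a basis exists when $\Lambda'$ and $\Lambda''$ are adjacent in the building, because an edge and a vertex lie in a common apartment. In general, join $\Lambda'$ to $\Lambda''$ by a chain of adjacent lattices and sum. We find that $[\Lambda,\Lambda'']-[\Lambda,\Lambda']$ is independent of $\Lambda$, and taking $\Lambda=\Lambda'$ gives \eqref{eq:cocycle}.

Now let $\Lambda=\cO^N$ and $\Lambda'=y\cO^N$, and mark $\Lambda,\Lambda',g\Lambda,g\Lambda'$ by $0,a,v,a$ respectively. If $b$ preserves $\Lambda$ and $\Lambda'$, then $v+g\cdot b$ preserves $g\Lambda$ and $g\Lambda'$. Hence
$$
[\Lambda,\Lambda']=-a\wedge b,\qquad[\Lambda',g\Lambda']=0,\qquad[g\Lambda',g\Lambda]=\omega+a\wedge b .
$$
By \eqref{eq:cocycle}, $[\Lambda,g\Lambda]=\omega$. On the other hand $l$ preserves $\Lambda$ and $g\Lambda$, so $[\Lambda,g\Lambda]=l\wedge v$.

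\smallskip
\emph{Step 3: an isotropic subspace.} On $\fg(K((t^{-1})))$ let $(v_1,v_2)$ be the coefficient of $t$ in $\tr(v_1v_2)$. Each of $L$ and $L'=g\cdot L$ is its own orthogonal complement. The subspace $t\fg(K[t])$ is isotropic and complementary to both. So
$$
H=t\fg(K[t])\cap(L+L')\cong(L+L')/L
$$
has dimension $\langle2\rho,\mu\rangle$. For $v_i=l_i+l_i'\in H$ put $\Omega(v_1,v_2)=(l_1,v_2)$. This is well defined, and it is skew because $(l_1',l_2')=0$. It is also non-degenerate: if $l_1\perp H$, then $l_1\in(L+L')^\perp\subset L'$, so $v_1\in L'\cap H=0$.

Let $\cT\subset H$ be the space of all $\partial g\,g^{-1}$, for single derivations $\partial$. It has dimension $\dim V$. It contains the directions of conjugation, so its $K(t)$-span has dimension at least $s$. By Steps 1 and 2, the coefficients of $t,\dots,t^{m-1}$ in $l\wedge v$ vanish. With $J=\lfloor m/2\rfloor-1$, this says that $\sum_{i=0}^Jt^{-i}\cT$ is an isotropic subspace of $H$. Its dimension is thus at most $\langle\rho,\mu\rangle$.

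For a finite-dimensional $K$-subspace $\cT'$, the elements of $\cT'\cap t\cT'$ give that many independent $K(t)$-linear relations on $\cT'$. So if its span has dimension at least $s$, then $\dim(\cT'+t^{-1}\cT')\ge\dim\cT'+s$. Applying this $J$ times gives $\dim V+Js\le\langle\rho,\mu\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{th:examples}: upper bounds}

The maximum defining $\fa$ is attained at the cocharacters $(1,\dots,1,1-n)$, $(1,\dots,1)$, $(2,0,\dots,0)$ and the coroot of the highest root, respectively. This gives the values of $\fa$ and the last assertion of the theorem.

Let $\kappa$ be the value claimed for $\kappa_0$, and let $m=\lfloor D/\kappa\rfloor$. We show that $E(D,m)\le O(1)$, and we omit terms $O(1)$ from now on. Put $z=d-s$. By Proposition \ref{p:iso}, it suffices to prove for each component $V\ne\{1\}$ of $X(D,m)$ that
\begin{equation}\label{eq:need}
2\beta+(d+z)m+\langle2\rho,\mu\rangle\le2\fa D .
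\end{equation}
For $\SL_n$ a direct argument is shorter.

\medskip
\noindent\emph{The group $\SL_n$.} Write $g=1+W$, and let $e_i$ be the trace of $\bigwedge^iW$. It is divisible by $t^{im}$ and has degree at most $iD$, and $e_1+\dots+e_n=0$. As $D\ge2m$, the intervals $[im,iD]$ cover $[m,nD]$. So $(e_i)$ lies in a linear space of dimension $\binom{n+1}2(D-m)-(nD-m)$. The largest fibre of $g\mapsto(e_i)$ is the unipotent one. It is enough to bound its dimension by $\binom n2(D-m)$, since the sum of the two bounds is $\fa D-dm$.

Let $W$ be nilpotent, with Jordan blocks $b_1\ge\dots\ge b_f$. The degree of $\bigwedge^i(1+uW)$ in $u$ is at most $i$. For $i=n-j$ with $j<f$ it is also at most $\sum_{a\le j}(b_a-1)$, because all but at most $j$ blocks enter through their determinant. Using the first bound for $i\le n-f$ and the second for the remaining $i$, we get
$$
\langle\rho,\mu\rangle=\sum_{i<n}\deg{\textstyle\bigwedge^i}g\le\Big[\binom{n-f+1}2+\sum_a(f-a)(b_a-1)\Big]D=\frac s2D,
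$$
since $s=n^2-\sum(2a-1)b_a$. Proposition \ref{p:iso} now bounds each component of the unipotent fibre by $\frac s2(D-m)\le\binom n2(D-m)$.

\medskip
In the remaining cases let $x_i^{\pm1}$ be the eigenvalues of $g$ in the symplectic or orthogonal representation, and put $y_i=x_i+x_i^{-1}-2$. The $y_i$ are integral over $K[t]$ and divisible by $t^{2m}$. At a pole of $t$ they satisfy $\deg y_i\le|\deg x_i|$. To bound $\beta$, we count the coefficients of polynomials in $K[t]$ over which the $y_i$ are algebraic.

\medskip
\noindent\emph{The group $\Sp_{2n}$.} Suppose that $b$ of the $y_i$ are non-zero and take $r$ distinct values. The $i$-th elementary symmetric function of these values is divisible by $t^{2im}$ and has degree at most $iD$. So $2\beta\le r(r+1)(\kappa-2)m$.

Put $a=n-b$, $f=\dim\ker(g-1)$, $i=\max(f-a,0)$ and $j=\max(i-b,0)$. If $j>0$, then $g-1$ has rank $n-j$, so at most $n-j$ coordinates of $\mu$ are non-zero. In all cases $\langle2\rho,\mu\rangle\le(\fa-j(j+1))D$. We have $\kappa-2=\frac n{n+2}$ and $\fa\kappa-d=n^2+2(\kappa-2)$. Hence \eqref{eq:need} follows from
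\begin{equation}\label{eq:sp}
z+(r-1)(r+2)\frac n{n+2}\le n^2+2j(j+1).
\end{equation}

On the generalised eigenspace for $1$, the Jordan type of $g$ dominates $(2^{a-i},1^{2i})$. So its centraliser in $\Sp_{2a}$ has dimension at most $a^2+i(i+1)$. This proves \eqref{eq:sp} for $r=0$.

Let $r\ge1$ and $l=r-1\le b-1$. The other eigenvalues contribute at most $(b-l)^2+l$ to $z$. If $a=0$, the left side of \eqref{eq:sp} is at most $(n-l)^2+l+ln\le n^2$. If $a\ge1$, it is at most
$$
(b-l)^2+l+l(l+3)+a^2+i(i+1)\le b^2+2(b-1)+a^2+i(i+1).
$$
It remains to see that $2(a-1)b+2+2j(j+1)-i(i+1)\ge0$. Put $i_0=i-j=\min(i,b)$. As $i\le a$, we have $(a-1)b\ge(i-1)i_0$. So the expression is at least $(i_0-1)(i_0-2)+j(j+1)\ge0$.

\medskip
\noindent\emph{The group $\Spin_n$.} Here $\sum|\deg x_i|\le2D=nm$, and \eqref{eq:need} follows from $2\beta/m+z\le n(n-3)/2$. If $g$ is unipotent, this holds because $s\ge2(n-3)\ge n$.

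Otherwise let $r_e$ be the number of non-zero values taken exactly $e$ times by the $y_i$. Put $b=\sum er_e$ and $j=n-2b$. Then $z\le\sum e^2r_e+\binom j2$, so it suffices to show that
\begin{equation}\label{eq:spin}
\beta/m\le b^2+bj-\tfrac12j-\tfrac12\sum_e(e^2+3e)r_e .
\end{equation}

Suppose first that $r_1=b$. The $i$-th elementary symmetric function of the $y$'s has $2D-2im$ free coefficients. Since $(\tr g)^2=\prod(y_i+4)$, the first of these functions is determined by the others and by $\tr g$. The polynomial $\tr g-N$ is divisible by $t^{2m}$ and has degree at most $D$. So $\beta\le\sum_{i\le b}(2D-2im)-D$, which is \eqref{eq:spin}.

Now suppose that some value is repeated. Let $D_e$ be the sum of $|\deg x|$ over the $r_e$ values of multiplicity $e$. Their product is a non-zero polynomial, so $D_e'=D_e-2r_em\ge0$. Also $\sum eD_e'\le jm$. The symmetric functions of these values have $r_e(r_e-1)m+r_eD_e'$ free coefficients in total. Since $r_e/e\le b-\frac32$ for all $e$, we get
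$$
\beta/m\le\sum_er_e(r_e-1)+j\big(b-\tfrac32\big).
$$
It remains to check that $\sum_er_e\big(r_e-1+\frac12(e^2+3e)\big)\le b^2+j$. The $e$-th term is at most $(er_e)^2$, except that it is larger by $r_1$ for $e=1$, and by $1$ for $(e,r_e)=(2,1)$. If two multiplicities occur, the cross terms of $b^2=(\sum er_e)^2$ are at least $r_1+1$. Otherwise the only exception is $b=2$, and then $j=n-4\ge1$.

\medskip
\noindent\emph{The group $G_2$.} Here \eqref{eq:need} follows from $2\beta/m+z\le8$. A non-trivial unipotent element has $z\le8$, so assume that $g$ is not unipotent. Its semisimple part then has infinite order, as $g\equiv1\bmod t$.

We have $x_1x_2x_3=1$. Hence the elementary symmetric functions of $y_1,y_2,y_3$ satisfy $e_1^2=4e_2+e_3$, with $\deg e_1\le D$ and $\deg e_3\le2D$. If $g$ is regular semisimple, then $z=2$ and $\beta\le(D-2m)+(2D-6m)=3m$. Otherwise exactly one positive root is trivial on the semisimple part. Then $z\le4$, and $(x_i)$ is $(x,x^{-1},1)$ or $(x,x,x^{-2})$ up to order. So the eigenvalues are algebraic over $e_1$, and $\beta\le D-2m=5m/3$.

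\subsection{Proof of Theorem \ref{th:examples}: lower bounds}

By \eqref{eq:mono}, it suffices to show that $E(D,m)\gg D$ when $D/m$ is slightly smaller than the claimed value. Put $e=D-m$.

For $\SL_n$ with $D<2m$, the coefficients of $t^j$ in $\det g-1$ vanish identically for $D<j<2m$. Counting the remaining equations gives $E(D,m)\ge2m-D$.

For the other groups, recall that the maps of degree $e$ from $\PP^1$ to a homogeneous Fano variety of Picard rank one and index $\iota$ form a family of dimension at least $\iota e$.

The projectivised minimal nilpotent orbit of $G_2$ has index $3$, and its elements $W$ satisfy $W^2=0$. The loops $1+t^mW$ therefore give $E(D,m)\ge3e-(6D-14m)=11m-3D$.

For $\Spin_n$, let $\mathcal W$ be the cone of decomposable bivectors with polynomial coefficients of degree at most $e$. Their squares in the Clifford algebra are scalars. The Grassmannian of planes has index $n$, so $\dim\mathcal W\ge ne$.

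For $\Sp_{2n}$, let $\mathcal W$ be the cone of all $W\in\fg[t]$ of degree at most $e$ with $W^2$ scalar. We claim that $\dim\mathcal W\ge\big(\binom{n+1}2+2\big)e$. Take a general symmetric $n\times n$ matrix $B$ of degree $e$ and a general polynomial $\Delta$ of degree $2e$. Choose a polynomial $\sigma$ with $\sigma^2\equiv\Delta\bmod\det B$, and let $Q$ be the polynomial part of $\sigma B^{-1}$. Then
$$
W=\begin{pmatrix}1&0\\Q&1\end{pmatrix}\begin{pmatrix}\sigma&B\\(\Delta-\sigma^2)B^{-1}&-\sigma\end{pmatrix}\begin{pmatrix}1&0\\-Q&1\end{pmatrix}\in\fg[t]
$$
has square $\Delta$ and upper right block $B$. Its upper left block $\sigma-BQ$ has degree less than $e$. So its lower left block $B^{-1}(\Delta-(\sigma-BQ)^2)$ has degree at most $e$. Thus $W\in\mathcal W$ and $W$ determines $(B,\Delta)$, which proves the claim.

In both cases take $W\in\mathcal W$ and a polynomial $u$ of degree at most $D-2m$. The matrix $1+t^{2m}u+t^mW$ lies in $X(D,m)$ if $W^2=2u+t^{2m}u^2$. These are $2e+1$ equations which hold at the origin, so
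$$
\dim X(D,m)\ge\dim\mathcal W+(D-2m)-2e .
$$
This gives
$$
E(D,m)\ge\tfrac{n-1}2\big((3n+4)m-(n+2)D\big)\quad\text{for }\Sp_{2n},
$$
and
$$
E(D,m)\ge\tfrac{n-3}2(nm-2D)\quad\text{for }\Spin_n .
$$
The proof of Theorem \ref{th:examples} is complete. \qed

\end{document}
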